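\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,bm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Specm}{Specm}
\DeclareMathOperator{\spn}{span}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title[Zhu's algebra and the $C_2$-algebra]{Zhu's algebra and the $C_2$-algebra have the same variety}
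\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finitely strongly generated $\mathbb{N}$-graded vertex operator algebra with finite-dimensional degree zero part, we prove that the natural map from the $C_2$-algebra onto the associated graded algebra of Zhu's algebra has nilpotent kernel. This proves a conjecture of Arakawa, and removes the hypothesis of classical freeness, up to nilpotent elements, from a theorem of Song and Zeng. It follows that every finitely strongly generated rational $\mathbb{N}$-graded vertex operator algebra is $C_2$-cofinite.
\end{abstract}

\maketitle

\section{Introduction}

To a vertex operator algebra (VOA) $V$, Zhu \cite{Z} attached an associative algebra $A(V)$ and a commutative algebra $R_V$. The first classifies the simple admissible modules, and it is finite-dimensional when $V$ is rational. The second defines the associated variety $X_V=\Specm R_V$. One calls $V$ \emph{$C_2$-cofinite} if $\dim R_V<\infty$, and this is the finiteness hypothesis in Zhu's theorem on modular invariance. He expected it to be automatic for rational VOAs.

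\begin{conjecture}[Zhu]\label{conj:Zhu}
An $\mathbb{N}$-graded rational VOA is $C_2$-cofinite.
\end{conjecture}

The two algebras are linked by a surjection
\[
\eta_V:R_V\twoheadrightarrow\gr A(V).
\]
It is bijective if $V$ has a PBW basis \cite{ALY}, and for the simple affine VOAs of types $A$ and $C$ at positive integer level \cite{FFL,FL}. Recently Song and Zeng \cite{SZ} proved that it is bijective whenever $V$ is classically free in the sense of \cite{EH}, and they deduced Conjecture \ref{conj:Zhu} for such $V$. Sun and Yang \cite{SY} obtained Conjecture \ref{conj:Zhu}, by classification, for VOAs strongly generated in degree two and for VOAs of CFT type generated in degree one.

In general $\eta_V$ is not injective. For the $E_8$ lattice one has $\dim R_V=4125$ and $\dim A(V)=1$ \cite{GG}. Arakawa \cite[Section 9]{A} conjectured that the two algebras nevertheless have the same variety, and proved this for admissible affine VOAs.

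\begin{conjecture}[Arakawa]\label{conj:Arakawa}
If $V$ is a simple, finitely strongly generated VOA of CFT type, then $X_V\cong\Specm\gr A(V)$.
\end{conjecture}

Our main result proves this conjecture. It assumes neither classical freeness nor simplicity.

\begin{theorem}\label{thm:main}
Let $V$ be a finitely strongly generated $\mathbb{N}$-graded VOA with $\dim V_0<\infty$. Then $\ker\eta_V$ is a nilpotent ideal of $R_V$. In particular $\eta_V$ identifies $\Specm\gr A(V)$ with $X_V$, and $\eta_V$ is an isomorphism if $R_V$ is reduced.
\end{theorem}

The conclusion is the best possible in this generality, since the order of nilpotency can be arbitrarily large (Example \ref{ex:E8}). The main application is the following criterion.

\begin{theorem}\label{thm:cofinite}
An $\mathbb{N}$-graded VOA $V$ is $C_2$-cofinite if and only if it is finitely strongly generated and $\dim A(V)<\infty$. In particular, Conjecture \ref{conj:Zhu} holds for every finitely strongly generated VOA.
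\end{theorem}

We do not prove that a rational VOA is finitely strongly generated; Dong and Zhang \cite{DZ} showed that it is finitely generated. By Theorem \ref{thm:cofinite}, this is exactly what remains of Conjecture \ref{conj:Zhu}. We also do not reprove the theorem of \cite{SZ}, which gives the finer conclusion $\ker\eta_V=0$ under its stronger hypothesis.

The proof is analytic. A point of $X_V$ defines correlation functions on the plane, while the relations of $A(V)$ are those of correlation functions on a cylinder. One would like to pass from the plane to a cylinder by taking a trace, but no graded module is attached to a point of $X_V$. The key step is a substitute for that trace. We put $\ell$ points on each of two concentric circles and regard the $2\ell$-point function as a bilinear form between two Hilbert spaces. The $p$-th powers of its singular values, for $p=(\log\ell)^2/\ell$, serve as Boltzmann weights. The resulting functional satisfies the relations of the cylinder up to an error $\ell^{-1}(\log\ell)^{O(1)}$, and its leading term is the given point of $X_V$.

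Several ingredients have earlier models. The plan of building a thermal state from the vacuum theory by a finite-volume approximation goes back to Buchholz and Junglas \cite{BJ}. Our moment bound follows the pattern of correlation inequalities for thermal states \cite{R} and of infrared bounds \cite{FSS}. The computation in Section \ref{sec5} is an approximate form of Zhu's recursion for trace functions, and Lemma \ref{lem:modes} is a quantitative form of the straightening argument of \cite{KL}.

Section \ref{sec2} collects preliminaries. Section \ref{sec3} constructs norms on $V$, and Section \ref{sec4} constructs the substitute for the trace and bounds its moments. Theorem \ref{thm:main} is proved in Section \ref{sec5}. Section \ref{sec6} contains applications and examples.

\section{Preliminaries}\label{sec2}

\subsection{Graded vertex algebras}
All vertex algebras are purely even, defined over $\mathbb{C}$, and graded as $V=\bigoplus_{n\in\mathbb{N}}V_n$. We write $Y(a,z)=\sum_ja_{(j)}z^{-j-1}$, so that $a_{(j)}$ has degree $\deg a-j-1$. A VOA is such an algebra with a conformal vector whose operator $L_0$ defines the grading. We use the formulas
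\begin{gather}
[a_{(m)},b_{(n)}]=\sum_{s\geq0}\binom ms(a_{(s)}b)_{(m+n-s)},\label{commutator}\\
Y(a_{(-1-m)}b,z)=\frac1{m!}\,{:}\partial^mY(a,z)\,Y(b,z){:}\qquad(m\geq0).\label{normal}
\end{gather}

Until the end of Section \ref{sec5} we assume that $V$ is finitely strongly generated and that $\dim V_0<\infty$. Fix homogeneous strong generators $u^1,\dots,u^r$ of degrees $d_1,\dots,d_r$. We arrange that they include a basis of $V_0$ containing $\bm1$, and that some $d_i$ is positive (the zero vector is allowed).

A \emph{letter} is an operator $u^i_{(-1-m)}$ with $m\geq0$ and $d_i+m\geq1$. There are at most $r$ letters of each degree. A \emph{monomial} is a product of letters applied to a generator of degree zero. The associated graded algebra of the Li filtration is commutative and is generated by the derivatives of the $u^i$ \cite{L}. Hence $V$ is spanned by the monomials whose letters occur in a fixed order, and
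\begin{equation}\label{growth}
\sum_n(\dim V_n)e^{-sn}\leq\dim V_0\prod_{k\geq1}(1-e^{-sk})^{-r}\leq e^{C/s}\qquad(0<s\leq1).
\end{equation}

\subsection{Zhu's algebra and the $C_2$-algebra}
Let $R_V=V/\spn\{a_{(-2)}b\}$, with the product induced by $a_{(-1)}b$. It is generated by the classes of the $u^i$. A \emph{character} of $V$ is a linear form $V\to\mathbb{C}$ induced by a unital algebra homomorphism $R_V\to\mathbb{C}$.

Zhu's algebra is $A(V)=V/O(V)$, where $O(V)$ is spanned by the vectors
\[
a\circ b=\Res_z\frac{(1+z)^{\deg a}}{z^2}Y(a,z)b.
\]
It is filtered by the images of the spaces $V_{\leq n}$. The map $\eta_V$ is a surjection of graded algebras \cite[Proposition 3.3]{ALY}. The class of $f\in V_\Delta$ lies in its kernel exactly when $f\in O(V)+V_{<\Delta}$.

We shall use the following variant of $O(V)$, which is due to Huang \cite{H} up to normalization. Write
\begin{equation}\label{cj}
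\begin{gathered}
\frac{e^z}{(e^z-1)^2}=\sum_{n\in\mathbb{Z}}\frac1{(z-2\pi\ii n)^2}=\frac1{z^2}+\sum_{j\geq0}c_jz^j,\\
c_j=\bigl(1+(-1)^j\bigr)\frac{(j+1)\zeta(j+2)}{(2\pi\ii)^{j+2}}.
\end{gathered}
\end{equation}

\begin{definition}
Let $a\diamond b=a_{(-2)}b+\sum_{j\geq0}c_ja_{(j)}b$, and let $\widetilde O(V)$ be the span of these vectors.
\end{definition}

\begin{lemma}\label{lem:cylinder}
If $V$ is a VOA, $f\in V_\Delta$ and $f\in O(V)+V_{<\Delta}$, then $f\in\widetilde O(V)+V_{<\Delta}$.
\end{lemma}

\begin{proof}
Put $Y[a,z]=Y(e^{zL_0}a,e^z-1)$. By the change of coordinate formula (\cite[Section 4.2]{Z}, \cite[Section 6.5]{FBZ}), there is an operator $\mathsf R=\exp(\sum_{j\geq1}\gamma_jL_j)$ such that $Y[\mathsf Ra,z]\mathsf Rb=\mathsf RY(a,z)b$. Substituting $e^z-1$ for $z$ in the definition of $a\circ b$ gives
\[
a\circ b=\Res_z\frac{e^z}{(e^z-1)^2}Y[a,z]b.
\]
Thus $O(V)=\mathsf R\widetilde O(V)$. The lemma follows because $\mathsf R^{-1}-1$ strictly lowers degrees.
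\end{proof}

This is the only place where the proof of Theorem \ref{thm:main} uses the conformal vector.

\subsection{Correlation functions}
For an operator $X$ on $V$, let $X^{(s)}$ denote its action on the $s$-th factor of a tensor power of $V$.

\begin{lemma}\label{lem:correlators}
Let $\phi$ be a character. Then $\phi(Y(v_1,z_1)\cdots Y(v_k,z_k)\bm1)$ is the expansion of a rational function $\Phi(\xi)$ of $z_1,\dots,z_k$, where $\xi=v_1\otimes\dots\otimes v_k$. It has poles only on the diagonals and is symmetric in the pairs $(v_s,z_s)$. If $\Phi(a,z;\xi)$ denotes the function with one more pair $(a,z)$, then
\begin{equation}\label{partial fractions}
\Phi(a,z;\xi)=\phi(a)\Phi(\xi)+\sum_s\sum_{j\geq0}(z-z_s)^{-j-1}\Phi\bigl(a^{(s)}_{(j)}\xi\bigr),
\end{equation}
and the Laurent expansion of $\Phi(a,z;\xi)$ at $z=z_s$ is $\Phi\bigl(Y(a,z-z_s)^{(s)}\xi\bigr)$.
\end{lemma}

\begin{proof}
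Let $\phi_n$ be the restriction of $\phi$ to $V_n$, extended by zero. For $\phi_n$, the rationality, the symmetry and the Laurent expansions are standard \cite[Section 4.5]{FBZ}. For $m\geq0$ we have $\phi_n(a_{(-1-m)}v)=\delta_{m,0}\phi(a)\phi_{n-\deg a}(v)$. Moving the nonnegative modes of $a$ to the right by \eqref{commutator} therefore gives \eqref{partial fractions} for $\phi_n$, with $\phi_{n-\deg a}$ in the first term on the right. By induction on $k$, the function attached to $\phi_n$ vanishes for $n>\sum_s\deg v_s$. Now sum over $n$.
\end{proof}

\subsection{Bilinear forms on Hilbert spaces}
Let $\cH_-,\cH_+$ be Hilbert spaces, with inner products $(\cdot|\cdot)$ linear in the first argument. A compact bilinear form $B$ on $\cH_-\times\cH_+$ has a singular value decomposition
\begin{equation}\label{SVD}
B(\xi,\xi')=\sum_k\sigma_k(\xi|e_k^-)(\xi'|e_k^+),
\end{equation}
where $\sigma_k>0$ and $(e^\pm_k)$ are orthonormal systems. For $0<p\leq1$ put $\|B\|_p^p=\sum_k\sigma_k^p$. This quantity is subadditive in $B$ \cite{Mc}. We write $B[X,X']$ for the form $B(X\xi,X'\xi')$. Then $\|B[X,X']\|_p\leq\|X\|\,\|X'\|\,\|B\|_p$.

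\begin{lemma}\label{lem:Jensen}
For a bounded operator $Y$ on $\cH_-$,
\[
\sum_k\sigma_k^p\|Y^*e_k^-\|^2\leq\|Y\|^{2-p}\,\|B[Y,1]\|_p^p.
\]
\end{lemma}

\begin{proof}
Let $H=\sum_k\sigma_k(\cdot|e_k^-)e_k^-$, and let $(\xi_\alpha)$ be an orthonormal eigenbasis of $Y^*H^2Y$. The left side equals $\sum_\alpha(H^pY\xi_\alpha|Y\xi_\alpha)$. By Jensen's inequality, this is at most $\sum_\alpha\|Y\xi_\alpha\|^{2-p}\|HY\xi_\alpha\|^p$. The nonzero numbers $\|HY\xi_\alpha\|$ are the singular values of $B[Y,1]$.
\end{proof}

\section{Norms on $V$ and their properties}\label{sec3}

\subsection{The norms $\|\cdot\|_M$}
\begin{definition}
Fix a Hilbert norm on $V_0$ with $\|\bm1\|=1$. For $M\geq1$, extend it recursively to $V_n$, $n\geq1$, by
\[
\|v\|_M^2=\min\Bigl\{\sum_{i,m}M^{2d_i}\|v_{i,m}\|_M^2\ \Big|\ v=\sum_{i,m}u^i_{(-1-m)}v_{i,m}\Bigr\}.
\]
The sums run over letters, and $v_{i,m}\in V_{n-d_i-m}$.
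\end{definition}

This is a quotient of a Hilbert norm, so it is a Hilbert norm, and the minimizing vectors $v_{i,m}$ depend linearly on $v$. By construction, a letter $u^i_{(-1-m)}$ has norm at most $M^{d_i}$. By induction on $n$,
\begin{equation}\label{compare}
\|v\|_M\leq\|v\|_{M'}\leq(M'/M)^n\|v\|_M\qquad(v\in V_n,\ M\leq M').
\end{equation}

\begin{lemma}\label{lem:modes}
There are a constant $K_0$, and a constant $C_a$ for each homogeneous $a\in V$, with the following property. Suppose that $N\geq2$, $M\geq N^{K_0}$, and that $n+\deg a$ and $n+\deg a-j-1$ are at most $N$. Then the following bounds hold on $V_n$.
\begin{enumerate}[label=(\roman*)]
\item $\|a_{(j)}\|_M\leq N^{C_a}M^{\deg a}$.
\item If $j\geq0$, then $\|a_{(j)}\|_M\leq N^{C_a}M^{\deg a-1}$.
\item $\|a_{(-1)}\|_M\leq C_aM^{\deg a}+N^{C_a}M^{\deg a-1}$.
\item If $a=(u^i_{(-1)})^k\bm1$ with $d_i\geq1$, then $\|a_{(-1)}-(u^i_{(-1)})^k\|_M\leq N^{C_a}M^{\deg a-1}$.
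\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_0$ bound the norms on $V_0$ of the operators $u^i_{(-1)}$ with $d_i=0$. We shall find $C_1$ such that, with $K_0=C_1+2$, we have on $V_n$, for $n+d_i\leq N$,
\begin{equation}\label{generator bound}
\begin{aligned}
\|u^i_{(j)}\|_M&\leq(n+1)N^{C_1}M^{d_i-1}&&(j\geq0),\\
\|u^i_{(-1)}\|_M&\leq C_0+nN^{C_1}M^{-1}&&(d_i=0).
\end{aligned}
\end{equation}

We first show that \eqref{generator bound} for $n+d_i\leq t$ implies (i)--(iv) for $n+\deg a\leq t$. We may assume that $a$ is a monomial. By \eqref{normal}, $a_{(j)}$ is a linear combination of products that contain one mode of each generator occurring in $a$. In each product the letters stand on the left, followed by a mode of the degree zero generator, followed by nonnegative modes. On $V_n$ only indices of absolute value at most $N+1$ contribute. So the absolute values of the coefficients add up to at most $N^{C}$, with $C$ depending only on $a$.

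A factor $u^i_{(s)}$ that is not a letter is applied to some $V_{n'}$ with $n'+d_i\leq n+\deg a$. Since $(n'+1)N^{C_1}\leq M$, every factor has norm at most $(C_0+1)M^{d_i}$. The sum of the $d_i$ is at most $\deg a$, so we obtain (i), with a constant that does not depend on $C_1$.

If $j\geq0$, every product contains a nonnegative mode. If $j=-1$, so does every product except one, namely the product of the letters of $a$ with the $(-1)$-mode of its degree zero generator. Applying the first line of \eqref{generator bound} to one nonnegative mode gives (ii)--(iv).

Now we prove \eqref{generator bound} by induction on $n+d_i$. For $n=0$ it follows from \eqref{compare} if $C_1$ is large. For $n\geq1$, take the minimizing decomposition $v=\sum u^k_{(-1-m)}v_{k,m}$ and write
\[
u^i_{(j)}v=\sum_{k,m}u^k_{(-1-m)}u^i_{(j)}v_{k,m}+\sum_{k,m}[u^i_{(j)},u^k_{(-1-m)}]v_{k,m}.
\]
By the definition of the norm, the first sum has norm at most $\|v\|_M$ times the largest norm of $u^i_{(j)}$ on a space $V_{n'}$ with $n'<n$.

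In the second sum we may assume $j<N$. By \eqref{commutator}, each commutator is a combination of modes of the finitely many vectors $u^i_{(s)}u^k$. These have degree at most $d_i+d_k-1$, and their modes act on $V_{n-d_k-m}$. So the induction hypothesis and (i) bound the commutator by $N^{C_2}M^{d_i+d_k-1}$, with $C_2$ independent of $C_1$. There are at most $rN$ terms, so the second sum has norm at most $rN^{C_2+1}M^{d_i-1}\|v\|_M$. It suffices to take $C_1\geq C_2+1+\log_2r$.
\end{proof}

\subsection{The norm $|\cdot|$}
Fix a positive common multiple $D$ of the positive $d_i$, and put
\[
w^i=(u^i_{(-1)})^{D/d_i}\bm1\in V_D\qquad(d_i\geq1).
\]
Next fix $K\geq\max(3,K_0)$, large enough in terms of the generators and $D$ for the two lemmas below. Finally, let $\ell$ be a large integer. From now on, constants $C$ may depend on $V$, $D$, $K$ and on fixed vectors and characters. They never depend on $\ell$ or on running indices.

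\begin{definition}
Put $M(n)=(n+\log\ell)^K$ and $\mu=M(0)$. Give $V$ the inner product in which the $V_n$ are orthogonal and
\[
|v|=M(n)^n\|v\|_{M(n)}\qquad(v\in V_n).
\]
Let $\sM$ act on $V_n$ by $M(n)$, and let $P_n$ be the projection onto $V_n$. Adjoints, and operator norms without a subscript, refer to this inner product.
\end{definition}

\begin{lemma}\label{lem:order}
Let $a\in V_{\leq D}$ be homogeneous. On $V_n$ we have
\begin{equation}\label{mode size}
\|a_{(j)}\|\leq CM(n)^{2\deg a-j-1}\qquad(j\geq-1),
\end{equation}
and $\|a_{(j)}\|\leq C_jM(n)^{2\deg a-j}$ for $j<-1$. Consequently, if $X$ is $a_{(j)}$ or its adjoint, then for every real $s$
\begin{equation}\label{order}
\|\sM^sX\sM^{-s-2\deg a}\|\leq
\begin{cases}C_s&(j=-1),\\ C_s\mu^{-1}&(j\geq0).\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
We may take $a$ from a fixed homogeneous basis of $V_{\leq D}$ and assume $K\geq C_a$. Put $h=\deg a+\max(0,-j-1)$, $N=n+h+\log\ell$, and $M=N^K=M(n+h)$. For $v\in V_n$, \eqref{compare} gives
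\[
|a_{(j)}v|\leq M^{n+\deg a-j-1}\|a_{(j)}v\|_M,\qquad
M^n\|v\|_M\leq\bigl(M/M(n)\bigr)^{2n}|v|\leq e^{2Kh}|v|.
\]
Since $N^{C_a}\leq M$, Lemma \ref{lem:modes} gives the first two bounds. For \eqref{order}, note that $M(n')/M(n)\leq(1+|n-n'|)^K$. The resulting power of $j+2$ is absorbed by $\mu^{-j}$. The bound for the adjoint follows by replacing $s$ with $-s-2\deg a$.
\end{proof}

\begin{lemma}\label{lem:decomposition}
There is $n_1$, independent of $\ell$, such that for $n>n_1$
\begin{equation}\label{decomposition}
P_n=\sum_{d_i\geq1}w^i_{(-1)}\kappa_{n,i}+\sum_i\sum_{m\geq1}u^i_{(-1-m)}\kappa_{n,i,m}.
\end{equation}
Here $\kappa_{n,i}:V_n\to V_{n-D}$ and $\kappa_{n,i,m}:V_n\to V_{n-d_i-m}$ are linear maps, extended by zero, and
\begin{gather*}
\|\kappa_{n,i}\|\leq CM(n)^{-2D},\qquad\|\kappa_{n,i,m}\|\leq CM(n)^{-2d_i-m},\\
\|u^i_{(-1-m)}\kappa_{n,i,m}\|\leq C.
\end{gather*}
\end{lemma}

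\begin{proof}
Put $k_0=\sum_{d_i\geq1}D/d_i$, $n_1=k_0\max_id_i$ and $M=M(n)$. Expand $v\in V_n$ by repeated minimizing decompositions for $\|\cdot\|_M$. Stop as soon as a letter with $m\geq1$ appears, or $k_0$ letters with $m=0$ have appeared. This gives
\[
v=\sum_WWv_W,\qquad M^{d(W)}\|v_W\|_M\leq\|v\|_M,
\]
where $d(W)$ is the sum of the $d_i$ over the letters of the word $W$, and $v_W$ is linear in $v$. There are at most $Cn$ words. Boundedly many of them have only letters with $m=0$, and boundedly many end with a given letter with $m\geq1$.

A word of the first kind contains at least $D/d_i$ copies of some $u^i_{(-1)}$. Move these copies to the left and replace their product by $w^i_{(-1)}$. In a word of the second kind, move the last letter to the left. By \eqref{commutator} and Lemma \ref{lem:modes}(i), the commutator of letters of $u^i$ and $u^k$ has norm at most $n^CM^{d_i+d_k-1}$. Together with Lemma \ref{lem:modes}(iv), this shows that these operations change $v$ by a vector $Fv$, where $F$ is linear and $\|F\|_M\leq n^CM^{-1}$. For $K$ large this is at most $1/2$.

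Composing with $(1-F)^{-1}$, we obtain \eqref{decomposition} with $\|\kappa_{n,i}\|_M\leq CM^{-D}$ and $\|\kappa_{n,i,m}\|_M\leq CM^{-d_i}$. The stated bounds follow because $|v'|\leq M^{n'}\|v'\|_M$ for $v'\in V_{n'}$ and $n'\leq n$, with equality for $n'=n$.
\end{proof}

\section{An approximate trace and its properties}\label{sec4}

\subsection{Notation}
Fix a character $\chi$. Define another character by $\phi(v)=\mu^{2\deg v}\chi(v)$ for homogeneous $v$. Put $\varepsilon=e^{2\pi\ii/\ell}$, and call the points
\[
z_x^-=\ell\varepsilon^x,\qquad z_x^+=2\ell\varepsilon^x\qquad(x\in\mathbb{Z}/\ell)
\]
the inner and outer \emph{sites}. Any two sites are at distance at least $6$. The circle of radius $2$ around a site is called its \emph{small circle}.

Let $\cH_\pm$ be the Hilbert completion of $V^{\otimes\ell}$, with factors indexed by the sites $z_x^\pm$. Let $B(\xi,\xi')=\Phi(\xi\otimes\xi')$ be the correlation function of $\phi$ evaluated at the $2\ell$ sites. Write $B_{N,N'}$ for its restriction to total degree $N$ in $\xi$ and total degree $N'$ in $\xi'$.

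For a rational function $g$ with Laurent expansions $g=\sum_j\gamma_{x,j}(z-z_x^\pm)^j$, put
\[
S^a_\pm(g)=\sum_{x,j}\gamma_{x,j}\,a^{(x)}_{(j)}.
\]
All our functions have poles only at sites. So $|\gamma_{x,j}|$ is at most $2^{-j}$ times the maximum of $|g|$ on the small circle around $z_x^\pm$. By \eqref{commutator},
\begin{equation}\label{S commutator}
[S_\pm^a(g),S_\pm^b(h)]=\sum_{j\geq0}S_\pm^{a_{(j)}b}\bigl(g^{(j)}h/j!\bigr).
\end{equation}
If $g$ vanishes at infinity and $g_\infty=\lim_{z\to\infty}zg(z)$, then Lemma \ref{lem:correlators} and the residue theorem give
\begin{equation}\label{Ward}
B[S_-^a(g),1]+B[1,S_+^a(g)]=g_\infty\,\phi(a)B.
\end{equation}

\subsection{Construction of the functionals}
\begin{lemma}\label{lem:decay}
If $N+N'\geq\ell^4$, then $\|B_{N,N'}\|\leq2^{-N-N'}$.
\end{lemma}

\begin{proof}
Put $T=N+N'$ and $M=M(T)$. Consider the spaces $\bigotimes_sV_{n_s}$, where $s$ runs over all $2\ell$ sites, with the tensor product of the norms $\|\cdot\|_M$. For $k\leq T$, let $b_k$ be the largest norm of the linear form $\Phi$ on such a space with $\sum n_s\leq k$. By \eqref{partial fractions}, $b_0\leq C^\ell$.

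If $n_s>0$, apply the minimizing decomposition at the site $s$. It has at most $rk$ terms $(u^i_{(-1-m)})^{(s)}\xi_{i,m}$, with $M^{d_i}\|\xi_{i,m}\|_M\leq\|\xi\|_M$. Use \eqref{Ward} with $g=(z-z_s)^{-1-m}$. It replaces the letter by $\delta_{m,0}\phi(u^i)$ and by the nonnegative modes $u^i_{(j)}$ at the other sites, with coefficients of absolute value at most $2^{-j}$. All the resulting vectors have total degree less than $k$. We have $|\phi(u^i)|\leq\ell$, and $\|u^i_{(j)}\|_M\leq M^{d_i}$ by \eqref{generator bound}. Hence $b_k\leq5r\ell k\,b_{k-1}$, and $b_T\leq C^\ell(5r\ell T)^T$.

By \eqref{compare}, $\|v\|_M\leq M^nM(n)^{-2n}|v|$ for $v\in V_n$, $n\leq T$. Also $M\leq(2T)^K$, and $\prod_sM(n_s)^{n_s}\geq(T/2\ell)^{KT}$ when $\sum n_s=T$, by the convexity of $t\log t$. There are at most $2^{T+2\ell}$ choices of $(n_s)$. Therefore
\[
\|B_{N,N'}\|\leq\bigl(C\ell^{2K+1}T^{1-K}\bigr)^T\leq(C/\ell)^T,
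\]
because $T\geq\ell^4$ and $K\geq3$.
\end{proof}

So $B$ extends to a compact form on $\cH_-\times\cH_+$. Take its decomposition \eqref{SVD}. Let $\sN$ act by $\ell+N$ on the part of total degree $N$ of $\cH_\pm$. By Lemma \ref{lem:decay}, the vectors $e_k^\pm$ lie in the domain of every power of $\sN$.

\begin{definition}
Put $p=(\log\ell)^2/\ell$ and $Z=\sum_k\sigma_k^p$. For an operator $X$ on $\cH_\pm$ put
\[
\av{X}_\pm=\frac1Z\sum_k\sigma_k^p\,(Xe_k^\pm|e_k^\pm),\qquad\nn{X}^2=\av{X^*X+XX^*}_\pm.
\]
\end{definition}

The next lemma shows that these sums converge for all the operators we use.

\begin{lemma}\label{lem:crude}
We have $1\leq Z<\infty$. For each fixed $s\geq0$ and large $\ell$,
\[
\av{\sN^sQ}_\pm\leq1,\qquad\av{\sN^s}_\pm\leq C\ell^{4s},\qquad\|B[\sN^s,\sN^s]\|_p^p\leq CZ,
\]
where $Q$ is the projection onto total degrees $\geq\ell^4$.
\end{lemma}

\begin{proof}
Since $B(\bm1^{\otimes\ell},\bm1^{\otimes\ell})=1$, we have $Z\geq1$. By \eqref{growth}, the part of total degree $N$ of $\cH_\pm$ has dimension at most $e^{pN/4+C\ell/p}$. For $N+N'\geq\ell^4$, Lemma \ref{lem:decay} then gives $\|B_{N,N'}\|_p^p\leq e^{-p(N+N')/4}$. Consequently
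\[
\sum_{N+N'\geq\ell^4}(\ell+N+N')^{2s}\|B_{N,N'}\|_p^p\leq1.
\]
The part of $B$ with $N,N'<\ell^4$ has finite rank, so $Z<\infty$. Lemma \ref{lem:Jensen}, applied to the projection onto each total degree $N\geq\ell^4$, gives the first bound, and the second follows. For the third, the part with $N,N'<\ell^4$ contributes at most $(2\ell^4)^{2sp}Z\leq CZ$, and the rest contributes at most $1$.
\end{proof}

\subsection{Basic inequalities}
\begin{definition}
A family of operators $X$ on $\cH_\pm$, depending on $\ell$ and possibly on other indices, is \emph{tempered} if there is $d$ such that $\|\sN^sX\sN^{-s-d}\|\leq C_s$ for every real $s$. It is \emph{negligible} if, in addition, $\av{XX^*}_\pm=O(\ell^{-A})$ for every $A$, uniformly in the other indices.
\end{definition}

Adjoints, products of boundedly many factors, and sums of $\ell^{O(1)}$ terms preserve temperedness. For $a\in V_{\leq D}$ and $j$ bounded below, the operators $a^{(x)}_{(j)}$ are tempered, by Lemma \ref{lem:order} and the last step of its proof. Hence $S^a_\pm(g)$ is tempered if the poles of $g$ have bounded order and $|g|\leq\ell^C$ on the small circles around the $z^\pm_x$. The operators $\kappa^{(x)}_{n,i,m}$ are tempered for the same reason, since their norms are at most $C\mu^{-m}$. Identities such as \eqref{Ward} extend by continuity to the vectors $e_k^\pm$. If $X$ is negligible, then $\av{X}_\pm=O(\ell^{-A})$ for every $A$, by the Cauchy--Schwarz inequality.

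The next two lemmas also hold with $\cH_-$ and $\cH_+$ interchanged.

\begin{lemma}\label{lem:negligible}
Let $Y$ be tempered on $\cH_-$. Suppose that
\[
B[Y,1]=\sum_\nu\gamma_\nu B[X_\nu,X'_\nu],
\]
where the families $X_\nu$, $X_\nu'$ are tempered and $\sum_\nu|\gamma_\nu|^p=O(\ell^{-A})$ for every $A$. Then $Y$ is negligible.
\end{lemma}

\begin{proof}
For a suitable $d\geq0$, the operators $\sN^{-d}X_\nu$, $\sN^{-d}X'_\nu$ and $Y_0=Y\sN^{-d}$ are uniformly bounded. By subadditivity and Lemma \ref{lem:crude},
\[
\|B[Y_0,1]\|_p^p\leq CZ\sum_\nu|\gamma_\nu|^p.
\]
So Lemma \ref{lem:Jensen} gives $\av{Y_0Y_0^*}_-=O(\ell^{-A})$ for every $A$. Finally $\av{YY^*}_-^2\leq\av{Y_0Y_0^*}_-\av{Y\sN^{2d}Y^*}_-$, and the last factor is at most $\ell^C$ by Lemma \ref{lem:crude}.
\end{proof}

\begin{lemma}\label{lem:KMS}
Let $S,S'$ be tempered, with $B[S,1]=cB[1,S']$ and $0<c\leq1$.
\begin{enumerate}[label=(\roman*)]
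\item $\av{S}_-=c\av{S'}_+$.
\item $\av{SS^*}_-\leq\av{S^*S}_-^{1-p/2}\,\bigl(c\,\nn{S'}\bigr)^p$.
\item If $T,T'$ are tempered and $B[T,1]=c^{-1}B[1,T']$, then
\[
\bigl|\av{ST}_--c^p\av{TS}_-\bigr|\leq p\,\bigl(\nn{S'}\,\nn{T}+\nn{S}\,\nn{T'}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s_{kl}=(Se_l^-|e_k^-)$, $s'_{kl}=(S'e_k^+|e_l^+)$ and $\rho_{kl}=\sigma_k/(c\sigma_l)$. Evaluating the hypothesis at $(e_l^-,e_k^+)$ gives $s'_{kl}=\rho_{kl}s_{kl}$, and the case $k=l$ proves (i). Evaluating it at $(\xi,e_k^+)$ shows that $S^*e_k^-$ lies in the closed span of the $e_l^-$. Thus
\[
Z\av{SS^*}_-=\sum_{k,l}\sigma_k^p|s_{kl}|^2=\sum_{k,l}\sigma_l^p|s_{kl}|^{2-p}|cs'_{kl}|^p.
\]
Now (ii) follows from H\"older's inequality, and from Bessel's inequality in the index $k$.

For (iii), put $t_{lk}=(Te_k^-|e_l^-)$ and $t'_{lk}=(T'e_l^+|e_k^+)$. As above, $t_{lk}=\rho_{kl}t'_{lk}$ and
\[
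Z\bigl(\av{ST}_--c^p\av{TS}_-\bigr)=\sum_{k,l}(\sigma_k^p-c^p\sigma_l^p)\,s_{kl}t_{lk}.
\]
If $\rho=\rho_{kl}\geq1$, the absolute value of the summand is
\[
\sigma_k^p\,\frac{1-\rho^{-p}}{\rho}\,|s'_{kl}||t_{lk}|\leq p\,\sigma_k^p|s'_{kl}||t_{lk}|.
\]
If $\rho<1$, it is
\[
c^p\sigma_l^p\,\rho(1-\rho^p)\,|s_{kl}||t'_{lk}|\leq p\,\sigma_l^p|s_{kl}||t'_{lk}|.
\]
Sum the first bound over $l$ and the second over $k$. The total is at most
\[
p\sum_k\sigma_k^p\bigl(\|S'e_k^+\|\|Te_k^-\|+\|Se_k^-\|\|T'e_k^+\|\bigr),
\]
and the Cauchy--Schwarz inequality gives (iii).
\end{proof}

\subsection{The moment bound}
Write $\sM_x=\sM^{(x)}$ and
\[
\Xi_\pm=\frac1\ell\sum_x\av{\sM_x^{4D}}_\pm.
\]
These numbers are finite by Lemma \ref{lem:crude}, but that lemma only bounds them by a large power of $\ell$. We now show that they are bounded by a power of $\log\ell$.

\begin{lemma}\label{lem:Parseval}
Let $a\in V_{\leq D}$ be homogeneous, and fix a sign. Let $g_m$ be rational functions with at most simple poles, all at sites, such that $g_m(\varepsilon z)=\varepsilon^{\nu_m}g_m(z)$ with the $\nu_m$ distinct modulo $\ell$. Suppose that $|g_m|\leq C/\ell$ on the small circles around the $z_x^\pm$. Then
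\[
\sum_m\nn{S_\pm^a(g_m)}^2\leq C\mu^{4\deg a-4D}\,\Xi_\pm.
\]
If the modes $a_{(-1)}$ are omitted from $S_\pm^a(g_m)$, the bound improves by a factor $\mu^{-2}$. This applies in particular when the $g_m$ are regular at the $z_x^\pm$.
\end{lemma}

\begin{proof}
We have
\[
S^a_\pm(g_m)=\sum_{j\geq-1}\gamma_{m,j}\cdot\frac1\ell\sum_x\varepsilon^{(\nu_m-j)x}a_{(j)}^{(x)},\qquad|\gamma_{m,j}|\leq C2^{-j}.
\]
For each $j$, apply Parseval's identity on $\mathbb{Z}/\ell$, then \eqref{order} and $\sM_x\geq\mu$. Sum over $j$ by Minkowski's inequality.
\end{proof}

\begin{proposition}\label{prop:moments}
We have $\Xi_\pm\leq C\mu^{4D}$.
\end{proposition}

\begin{proof}
For $0\leq m<\ell$ put
\begin{equation}\label{gpm}
g_m^-(z)=\frac{(z/\ell)^{\ell-m}}{z\bigl((z/\ell)^\ell-1\bigr)},\qquad
g_m^+(z)=\frac{(z/2\ell)^{m+1}}{z\bigl((z/2\ell)^\ell-1\bigr)}.
\end{equation}
The poles of $g_m^\pm$ are the sites $z_x^\pm$. They are simple, with residues $\varepsilon^{-mx}/\ell$ for $g_m^-$ and $\varepsilon^{(m+1)x}/\ell$ for $g_m^+$. We have $|g_m^\pm|\leq C/\ell$ on the small circles around the $z_x^\pm$, and $|g_m^\pm|\leq C2^{-m}/\ell$ on those around the $z_x^\mp$. The number $(g_m^\pm)_\infty$ is $1$ for one value of $m$ and $0$ for the others.

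Fix a sign. We drop it from $\av{\cdot}_\pm$, $g_m^\pm$ and $z_x^\pm$, and we put $\Xi=\Xi_-+\Xi_+$.

\smallskip
\emph{Step 1.} We claim that, for each $w=w^i$,
\begin{equation}\label{step 1}
\frac1\ell\sum_x\bigl\langle w^{(x)}_{(-1)}(w^{(x)}_{(-1)})^*\bigr\rangle\leq C\mu^{4D}+\frac{C\,\Xi}{\log\ell}.
\end{equation}
Put
\[
S_m=S_\pm^w(g_m)-(g_m)_\infty\phi(w),\qquad S'_m=-2^mS^w_\mp(g_m).
\]
By \eqref{Ward}, this pair satisfies the hypothesis of Lemma \ref{lem:KMS} with $c=2^{-m}$. Put $X_m=\av{S_mS_m^*}$ and $Y_m=\nn{S_m'}^2$. Lemma \ref{lem:Parseval} gives $\sum_mY_m\leq C\mu^{-2}\Xi$.

Up to a scalar, $S_m=\sum_xO_x$, where $O_x$ acts only on the factor $x$. By \eqref{order}, $O_x^*O_x\leq C\ell^{-2}\sM_x^{4D}$. Operators on different factors commute, so
\[
\av{S_m^*S_m}-X_m=\sum_x\av{O_x^*O_x-O_xO_x^*}\leq\delta,\qquad\delta:=C\Xi/\ell.
\]
Lemma \ref{lem:KMS}(ii) now gives
\[
X_m\leq(X_m+\delta)^{1-p/2}(4^{-m}Y_m)^{p/2}.
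\]
If $X_m>2Y_m$, then $4^{-m}Y_m\leq2^{-m-1}(X_m+\delta)$, whence $X_m\leq2^{-p(m+1)/2}(X_m+\delta)$. So in every case
\[
X_m\leq2Y_m+\frac{C\delta}{p(m+1)}.
\]
Since $p\ell=(\log\ell)^2$, summation gives $\sum_mX_m\leq C\Xi/\log\ell$.

The part of $S_m$ that involves the modes $w_{(-1)}$ is a Fourier coefficient of the function $x\mapsto w_{(-1)}^{(x)}$. The other modes are controlled by Lemma \ref{lem:Parseval}, with the factor $\mu^{-2}$. The scalar term occurs for only one $m$, and $|\phi(w)|^2\leq C\mu^{4D}$. So Parseval's identity proves \eqref{step 1}.

\smallskip
\emph{Step 2.} We treat the letters with $m\geq1$. Let $h=\ell g_{\ell-1}$. Then $|h|$ is bounded above and below by positive constants on the circles of radius $1$ and $2$ around the $z_x$, and $|h|\leq C2^{-\ell}$ on the small circles around the opposite sites.

Given $x$ and $m\geq1$, let $q$ be the Taylor polynomial of degree $m$ of $1/h$ at $z_x$, and put
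\[
g(z)=\frac{h(z)q(z)}{(z-z_x)^{m+1}}.
\]
Then $g_\infty=0$, and $g-(z-z_x)^{-m-1}$ has at most simple poles, all among the $z_y$. For $|z-z_x|>1$,
\[
g(z)=\frac{h(z)}{2\pi\ii}\oint_{|t-z_x|=1}\frac{dt}{h(t)(z-t)(t-z_x)^{m+1}}.
\]
Hence, uniformly in $m$, we have $|g|\leq C/(1+|z_x-z_y|)$ on the small circle around $z_y$, and $|g|\leq C2^{-\ell}$ on the small circles around the opposite sites. For $u=u^i$ we can therefore write
\begin{gather*}
u^{(x)}_{(-1-m)}=S^u_\pm(g)-E,\qquad E=\sum_y\sum_{j\geq-1}\gamma_{y,j}u^{(y)}_{(j)},\\
|\gamma_{y,j}|\leq\frac{C2^{-j}}{1+|z_x-z_y|}.
\end{gather*}

Let $n>n_1$ and $\kappa=\kappa^{(x)}_{n,i,m}$. The operator $G=S_\pm^u(g)\kappa=u^{(x)}_{(-1-m)}\kappa+E\kappa$ is tempered by Lemma \ref{lem:decomposition}. By \eqref{Ward}, inserting $G$ in $B$ amounts to inserting $\kappa$ on the same side and $-S^u_\mp(g)$ on the opposite side. The last operator is $2^{-\ell}$ times a tempered one, and $2^{-\ell p}=2^{-(\log\ell)^2}$. By Lemma \ref{lem:negligible}, $G$ is negligible, uniformly in $x,n,i,m$.

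To estimate $E\kappa$, put $n'=n-d_i-m$. We have
\[
M(n)^{2D-2d_i-m+1}\leq CM(n')^{2D-2d_i},
\]
because either the left side is at most $1$, or $m$ is bounded. Let $e$ be one of the $e_k^\pm$. By Lemma \ref{lem:decomposition}, \eqref{order} and Young's inequality,
\begin{align*}
M(n)^{2D}\|\kappa^*E^*e\|&\leq\frac C{M(n)}\|\sM_x^{2D-2d_i}E^*e\|\\
&\leq\frac C{M(n)}\sum_y\frac{\|\sM_x^{2D}e\|+\|\sM_y^{2D}e\|}{1+|z_x-z_y|}.
\end{align*}
We have $\sum_y(1+|z_x-z_y|)^{-1}\leq C\log\ell$. Squaring and averaging over $e$ and $x$, we obtain
\begin{equation}\label{step 2}
\frac1\ell\sum_xM(n)^{4D}\av{E\kappa(E\kappa)^*}\leq\frac{C(\log\ell)^2}{M(n)^2}\,\Xi.
\end{equation}

\smallskip
\emph{Step 3.} Take adjoints in \eqref{decomposition} at the site $x$. There are at most $rn$ pairs $(i,m)$, so for $n>n_1$
\begin{align*}
M(n)^{4D}\|P_n^{(x)}e\|^2\leq{}&C\sum_{d_i\geq1}\bigl\|\bigl((w^i_{(-1)})^*P_n\bigr)^{(x)}e\bigr\|^2\\
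&+Cn\,M(n)^{4D}\sum_{i,m}\bigl(\|G^*e\|^2+\|\kappa^*E^*e\|^2\bigr).
\end{align*}
Sum over $n_1<n\leq\ell^4$, and average over $e$ and $x$. The first terms are bounded by \eqref{step 1}, since different $n$ give orthogonal vectors. The terms with $G$ contribute $O(1)$, since there are only $\ell^{O(1)}$ of them and their coefficients are $\ell^{O(1)}$. By \eqref{step 2}, the terms with $E$ contribute at most
\[
C(\log\ell)^2\,\Xi\sum_nn^2M(n)^{-2}\leq C(\log\ell)^{5-2K}\,\Xi\leq\frac{C\,\Xi}{\log\ell}.
\]
The degrees $n\leq n_1$ contribute at most $C\mu^{4D}$ to $\Xi_\pm$, and the degrees $n>\ell^4$ contribute at most $1$ by Lemma \ref{lem:crude}. Adding the inequalities for the two signs, we get
\[
\Xi\leq C\mu^{4D}+C\Xi/\log\ell.
\]
As $\Xi$ is finite, the proposition follows for large $\ell$.
\end{proof}

\section{Proof of the main theorem}\label{sec5}

\subsection{Notation}
We now write $\av{\cdot}$ for $\av{\cdot}_-$, and $X\equiv Y$ if $X-Y$ is negligible. Put
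\[
\beta=p\log2,\qquad\tau=\beta\ell=(\log2)(\log\ell)^2.
\]
For integers $|m|<\ell/2$ and $v\in V_{\leq D}$, define
\begin{gather*}
\Lambda(z)=\frac1{\bigl(1-(\ell/z)^\ell\bigr)\bigl(1-(z/2\ell)^\ell\bigr)},\qquad g_m(z)=\frac{(z/\ell)^m\Lambda(z)}z,\\
v[m]=S_-^v(g_m),\qquad v[m]'=-2^{-m}S_+^v(g_m).
\end{gather*}
The function $g_m$ has simple poles at the sites, no other poles, and $(g_m)_\infty=0$. For homogeneous $v$, \eqref{Ward}, Lemma \ref{lem:Parseval} and Proposition \ref{prop:moments} give
\begin{gather}
B\bigl[v[m],1\bigr]=2^mB\bigl[1,v[m]'\bigr],\label{intertwine}\\
\sum_m\bigl(\nn{v[m]}^2+\nn{v[m]'}^2\bigr)\leq C\mu^{4\deg v}.\label{square sum}
\end{gather}
On the circles of radii $5\ell/4$, $3\ell/2$ and $7\ell/4$, the function $\Lambda-1$ and each of its derivatives are $O(e^{-c\ell})$ for some $c>0$. So $v[m]$ should behave like the Fourier mode $\oint(z/\ell)^mY(v,z)\,dz/(2\pi\ii z)$. The next lemma makes this precise.

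\subsection{Relations among the operators $v[m]$}
\begin{lemma}\label{lem:relations}
Let $a,b$ be homogeneous with $\deg a+\deg b<D$, let $|k|\leq D$, and put $m_0=\lfloor\ell/4\rfloor$.
\begin{enumerate}[label=(\roman*)]
\item For $v\in V_{\leq D}$ we have $v[0]\equiv S_-^v(g_0^-)$, with $g_0^-$ as in \eqref{gpm}.
\item Uniformly for $|m|\leq m_0$,
\[
\bigl[a[m],b[k-m-1]\bigr]\equiv\sum_{j\geq0}\binom{m-1}j\ell^{-j-1}(a_{(j)}b)[k-j-2].
\]
\item We have
\[
(a_{(-2)}b)[k]\equiv\frac1\ell\sum_{m=1}^{m_0}m\bigl(a[-m]\,b[k+m-1]-b[k-m-1]\,a[m]\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ and $z$ lie on two different circles among the three above. Apply \eqref{partial fractions} once to $\Phi(v,z;\xi\otimes\xi')$, and twice to $\Phi(a,t;b,z;\xi\otimes\xi')$. Each of these bilinear forms in $(\xi,\xi')$ becomes a sum $\sum_\nu\gamma_\nu B[X_\nu,X'_\nu]$. The operators $X_\nu,X'_\nu$ do not depend on $t,z$. They are products of at most two nonnegative modes or values of $\phi$, so they are tempered. Apart from boundedly many choices, the index $\nu$ consists of at most two sites and two integers $j,j'\geq0$, and $|\gamma_\nu(t,z)|\leq2^{-j-j'}$.

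Integrate such a form over the circles against a kernel of size $O(e^{-c\ell})$. The new coefficients satisfy
\[
\sum_\nu|\gamma_\nu|^p\leq C\ell^2p^{-2}e^{-c(\log\ell)^2},
\]
which is $O(\ell^{-A})$ for every $A$. In each of (i)--(iii), the difference $Y$ of the two sides is tempered. By Lemma \ref{lem:negligible}, it suffices to write $B[Y,1]$ as a sum of boundedly many such integrals.

If the only poles of $h$ in $|z|<2\ell$ are inner sites, Lemma \ref{lem:correlators} gives
\begin{equation}\label{contour}
B(S_-^v(h)\xi,\xi')=\frac1{2\pi\ii}\oint h(z)\,\Phi(v,z;\xi\otimes\xi')\,dz,
\end{equation}
over any of the three circles. On $|z|=3\ell/2$, the functions
\[
g_0-g_0^-\qquad\text{and}\qquad\frac{g_m^{(j)}g_{k-m-1}}{j!}-\binom{m-1}j\ell^{-j-1}g_{k-j-2}
\]
are exponentially small in $\ell$. Together with \eqref{S commutator}, this proves (i) and (ii).

For (iii), let $|z|=3\ell/2$. By Lemma \ref{lem:correlators},
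\[
\Phi(a_{(-2)}b,z;\cdot)=\frac1{2\pi\ii}\Bigl(\oint_{|t|=7\ell/4}-\oint_{|t|=5\ell/4}\Bigr)\frac{\Phi(a,t;b,z;\cdot)}{(t-z)^2}\,dt.
\]
As in \eqref{contour}, the product $a[m]\,b[m']$ corresponds to the kernel $g_m(t)g_{m'}(z)$ with $|t|=7\ell/4$. The product $b[m']\,a[m]$ corresponds to the same kernel with $|t|=5\ell/4$. Hence $B[Y,1]$ is the difference of two double integrals, with kernels
\begin{align*}
&g_k(z)\Bigl(\frac1{(t-z)^2}-\Lambda(t)\sum_{m=1}^{m_0}m\,z^{m-1}t^{-m-1}\Bigr)&&(|t|=7\ell/4),\\
&g_k(z)\Bigl(\frac1{(t-z)^2}-\Lambda(t)\sum_{m=1}^{m_0}m\,t^{m-1}z^{-m-1}\Bigr)&&(|t|=5\ell/4).
\end{align*}
Both are exponentially small in $\ell$.
\end{proof}

\begin{proposition}\label{prop:cylinder}
For $a,b,k$ as in Lemma \ref{lem:relations},
\[
\av{(a_{(-2)}b)[k]}+\sum_{j\geq0}c_j\Bigl(\frac{2\pi\ii}\tau\Bigr)^{j+2}\av{(a_{(j)}b)[k-j-2]}=O(p\mu^{2D}).
\]
\end{proposition}

\begin{proof}
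For $1\leq m\leq m_0$, let $(S,T)$ be either of the pairs
\[
(a[-m],\,b[k+m-1]),\qquad(b[k-m-1],\,a[m]).
\]
By \eqref{intertwine}, Lemma \ref{lem:KMS}(iii) applies with $c=2^{-m}$, after the bounded factor $2^{k-1}$ is absorbed into $S'$ or $T'$. So
\[
\av{ST}=e^{-\beta m}\av{TS}+\epsilon_m,
\]
and $\sum_m|\epsilon_m|\leq Cp\mu^{2D}$ by \eqref{square sum} and the Cauchy--Schwarz inequality. Equivalently,
\[
\av{ST}=\frac{\av{[T,S]}}{e^{\beta m}-1}+\frac{\epsilon_m}{1-e^{-\beta m}}.
\]
Substitute this in Lemma \ref{lem:relations}(iii). The errors add up to $O(p\mu^{2D})$, because
\[
\frac m{\ell(1-e^{-\beta m})}\leq\frac m\ell+\frac1\tau\leq1.
\]
Evaluating the commutators by Lemma \ref{lem:relations}(ii), we obtain
\[
\av{(a_{(-2)}b)[k]}=-\sum_{j\geq0}\theta_j\av{(a_{(j)}b)[k-j-2]}+O(p\mu^{2D}),
\]
where
\[
\theta_j=\ell^{-j-2}\sum_{m=1}^{m_0}\frac m{e^{\beta m}-1}\Biggl(\binom{m-1}j+\binom{-m-1}j\Biggr).
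\]
Only the values $j<D$ occur. The sum of the two binomial coefficients is $(1+(-1)^j)m^j/j!$ plus a polynomial in $m$ of degree less than $j$. Extending the sum over $m$ to infinity changes it by at most $\ell^Ce^{-\tau/4}$. Comparison with an integral gives, for each integer $s\geq0$,
\[
\sum_{m\geq1}\frac{m^{s+1}}{e^{\beta m}-1}=\beta^{-s-2}\bigl((s+1)!\,\zeta(s+2)+O(\beta)\bigr).
\]
By \eqref{cj}, it follows that $\theta_j=c_j(2\pi\ii/\tau)^{j+2}+O(\beta)$. The expectations multiplying the $\theta_j$ are $O(\mu^{2D})$ by \eqref{square sum}, and this finishes the proof.
\end{proof}

\subsection{Conclusion of the proof}
The next statement does not require a conformal vector.

\begin{theorem}\label{thm:general}
Let $V$ be a finitely strongly generated $\mathbb{N}$-graded vertex algebra with $\dim V_0<\infty$. If $f\in V_\Delta$ lies in $\widetilde O(V)+V_{<\Delta}$, then $\chi(f)=0$ for every character $\chi$.
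\end{theorem}

\begin{proof}
Write $f=f'+\sum_sa^s\diamond b^s$, where $f'\in V_{<\Delta}$, the sum is finite, and the $a^s,b^s$ are homogeneous. In Section \ref{sec3}, choose $D$ greater than $\Delta$ and than every $\deg a^s+\deg b^s$. Define a linear form $\psi$ on $V_{\leq D}$ by
\[
\psi(v)=\Bigl(\frac\tau{2\pi\ii}\Bigr)^n\av{v[n-\Delta]}\qquad(v\in V_n).
\]
Proposition \ref{prop:cylinder}, with $k=\deg a^s+\deg b^s+1-\Delta$, gives
\[
\psi(a^s\diamond b^s)=O(p\tau^D\mu^{2D}).
\]
This tends to $0$ as $\ell\to\infty$, since $p\ell$, $\tau$ and $\mu$ are bounded by powers of $\log\ell$. By \eqref{square sum},
\[
\psi(f')=O\bigl((\tau\mu^2)^{\Delta-1}\bigr).
\]

It remains to compute $\psi(f)$. Since $(g_0^-)_\infty=1$, \eqref{Ward} and Lemma \ref{lem:KMS}(i) give
\[
\av{S_-^f(g_0^-)}=\phi(f)-\av{S_+^f(g_0^-)}_+.
\]
The function $g_0^-$ is regular at the outer sites. So the last term is $O(\mu^{2\Delta-1})$, by Lemma \ref{lem:Parseval} and Proposition \ref{prop:moments}. Using Lemma \ref{lem:relations}(i) and $\phi(f)=\mu^{2\Delta}\chi(f)$, we get
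\[
\psi(f)=\Bigl(\frac{\tau\mu^2}{2\pi\ii}\Bigr)^\Delta\bigl(\chi(f)+O(\mu^{-1})\bigr).
\]
Divide the equality $\psi(f)=\psi(f')+\sum_s\psi(a^s\diamond b^s)$ by $(\tau\mu^2)^\Delta$ and let $\ell\to\infty$. This gives $\chi(f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The ideal $\ker\eta_V$ is graded. By Lemma \ref{lem:cylinder} and Theorem \ref{thm:general}, its homogeneous elements vanish under every character. Since $R_V$ is a finitely generated commutative algebra, the Nullstellensatz shows that $\ker\eta_V$ lies in the nilradical, which is a nilpotent ideal.
\end{proof}

\section{Applications of the main theorem}\label{sec6}

\begin{corollary}\label{cor:GK}
Under the hypotheses of Theorem \ref{thm:main}, the Gelfand--Kirillov dimension of $A(V)$ equals $\dim X_V$.
\end{corollary}

\begin{proof}
The filtration of $A(V)$ has finite-dimensional pieces, and $\gr A(V)$ is finitely generated and commutative. So the Gelfand--Kirillov dimension of $A(V)$ is the Krull dimension of $\gr A(V)$. By Theorem \ref{thm:main}, this is $\dim X_V$.
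\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cofinite}]
Suppose that $\dim R_V<\infty$. Then $\dim A(V)<\infty$ because $\eta_V$ is surjective, and homogeneous lifts of a basis of $R_V$ strongly generate $V$ \cite{L}.

Conversely, suppose that $V$ is finitely strongly generated and $\dim A(V)<\infty$. The algebra $A(V)$ acts on $V_0$, and the class of $v\in V_0$ sends $\bm1$ to $v$. So $V_0$ embeds in $A(V)$, and Theorem \ref{thm:main} applies. Thus $R_V$ is a finitely generated algebra with finitely many maximal ideals, and it is finite-dimensional.

The last assertion holds because Zhu's algebra of a rational VOA is finite-dimensional \cite{Z,DLM2}.
\end{proof}

Dong, Li and Mason \cite{DLM1} conjectured that every rational VOA is regular, that is, that all its weak modules are direct sums of simple ordinary modules. Part (i) below proves this for finitely strongly generated VOAs of CFT type.

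\begin{corollary}
Let $V$ be a finitely strongly generated $\mathbb{N}$-graded VOA.
\begin{enumerate}[label=(\roman*)]
\item If $V$ is rational and of CFT type, then $V$ is regular.
\item If $V$ is simple and self-contragredient, then $V$ is rational if and only if $A(V)$ is finite-dimensional and semisimple. In that case $V$ is $C_2$-cofinite.
\end{enumerate}
\end{corollary}

\begin{proof}
A rational $C_2$-cofinite VOA of CFT type is regular \cite[Theorem 4.5]{ABD}, so (i) follows from Theorem \ref{thm:cofinite}. In (ii), the condition on $A(V)$ is necessary by \cite{Z,DLM2}. If it holds, then $V$ is $C_2$-cofinite by Theorem \ref{thm:cofinite}. McRae \cite{M} proved that a simple self-contragredient $\mathbb{N}$-graded $C_2$-cofinite VOA with semisimple Zhu algebra is rational.
\end{proof}

We close with two examples on the limits of Theorem \ref{thm:main}. The first shows that there is no uniform bound on the order of nilpotency.

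\begin{example}\label{ex:E8}
Let $U$ be the VOA of the $E_8$ lattice and $V=U^{\otimes k}$. Then $A(V)=\mathbb{C}$ and $R_V=R_U^{\otimes k}$, with $\dim R_U=4125$ \cite{GG}. So $\ker\eta_V$ is the ideal of elements of positive degree, and its $k$-th power is not zero.
\end{example}

The second shows that the conformal vector cannot be omitted.

\begin{example}
Let $V=\mathbb{C}[u]$ with $\deg u=1$ and $Y(a,z)b=ab$. This is a graded vertex algebra strongly generated by $u$. We have $a_{(-2)}b=0$ and $u\circ b=ub$. Hence $R_V=\mathbb{C}[u]$, while $A(V)=\mathbb{C}$.
\end{example}

\begin{thebibliography}{DLM2}

\bibitem[ABD]{ABD} T.~Abe, G.~Buhl and C.~Dong, \emph{Rationality, regularity, and $C_2$-cofiniteness}, Trans. Amer. Math. Soc. 356 (2004), 3391--3402.

\bibitem[A]{A} T.~Arakawa, \emph{Rationality of $W$-algebras: principal nilpotent cases}, Ann. of Math. 182 (2015), 565--604.

\bibitem[ALY]{ALY} T.~Arakawa, C.~H.~Lam and H.~Yamada, \emph{Zhu's algebra, $C_2$-algebra and $C_2$-cofiniteness of parafermion vertex operator algebras}, Adv. Math. 264 (2014), 261--295.

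\bibitem[BJ]{BJ} D.~Buchholz and P.~Junglas, \emph{On the existence of equilibrium states in local quantum field theory}, Comm. Math. Phys. 121 (1989), 255--270.

\bibitem[DLM1]{DLM1} C.~Dong, H.~Li and G.~Mason, \emph{Regularity of rational vertex operator algebras}, Adv. Math. 132 (1997), 148--166.

\bibitem[DLM2]{DLM2} C.~Dong, H.~Li and G.~Mason, \emph{Twisted representations of vertex operator algebras}, Math. Ann. 310 (1998), 571--600.

\bibitem[DZ]{DZ} C.~Dong and W.~Zhang, \emph{Rational vertex operator algebras are finitely generated}, arXiv:0806.2346.

\bibitem[EH]{EH} J.~van Ekeren and R.~Heluani, \emph{Chiral homology of elliptic curves and Zhu's algebra}, arXiv:1804.00017.

\bibitem[FFL]{FFL} B.~Feigin, E.~Feigin and P.~Littelmann, \emph{Zhu's algebras, $C_2$-algebras and abelian radicals}, Canad. J. Math. 63 (2011), 551--579.

\bibitem[FL]{FL} E.~Feigin and P.~Littelmann, \emph{Zhu's algebra and the $C_2$-algebra in the symplectic and the orthogonal cases}, arXiv:0911.2957.

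\bibitem[FBZ]{FBZ} E.~Frenkel and D.~Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[FSS]{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. 50 (1976), 79--95.

\bibitem[GG]{GG} M.~R.~Gaberdiel and T.~Gannon, \emph{Zhu's algebra, the $C_2$ algebra, and twisted modules}, arXiv:0811.3892.

\bibitem[H]{H} Y.-Z.~Huang, \emph{Differential equations, duality and modular invariance}, Commun. Contemp. Math. 7 (2005), 649--706.

\bibitem[KL]{KL} M.~Karel and H.~Li, \emph{Certain generating subspaces for vertex operator algebras}, J. Algebra 217 (1999), 393--421.

\bibitem[L]{L} H.~Li, \emph{Abelianizing vertex algebras}, Comm. Math. Phys. 259 (2005), 391--411.

\bibitem[Mc]{Mc} C.~A.~McCarthy, \emph{$c_p$}, Israel J. Math. 5 (1967), 249--271.

\bibitem[M]{M} R.~McRae, \emph{On rationality for $C_2$-cofinite vertex operator algebras}, arXiv:2108.01898.

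\bibitem[R]{R} G.~Roepstorff, \emph{Correlation inequalities in quantum statistical mechanics and their application in the Kondo problem}, Comm. Math. Phys. 46 (1976), 253--262.

\bibitem[SZ]{SZ} B.~Song and X.~Zeng, \emph{Zhu's algebra and the $C_2$-algebra of a classically free vertex operator algebra}, arXiv:2606.14407.

\bibitem[SY]{SY} J.~Sun and R.~Yang, \emph{Classification and $C_2$-cofiniteness of rational vertex operator algebras generated in low conformal weights}, arXiv:2611.06983.

\bibitem[Z]{Z} Y.~Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. 9 (1996), 237--302.

\end{thebibliography}

\end{document}
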